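\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\thesubsection{\arabic{subsection}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmks}{Remarks}

\newcommand{\ol}{\overline}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Small faces of polytopes in nearly quadratic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a convex polytope with $\Phi$ flags, we show that a suitable choice of
$O(\log\log\Phi)$ ranks accounts for all the flags, up to a controlled
factor. Combining this with the hard Lefschetz theorem for intersection
cohomology, we prove that every convex polytope of dimension at least
$Ck^2(\log k)^{23}$ has a $k$-dimensional face with $O(k)$ facets and a
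quotient which is a $k$-simplex.
\end{abstract}

\maketitle

\subsection{Introduction}
Let $P$ be a convex polytope, not necessarily simple or rational. The
\emph{rank} of a face $F$ is $\rk F=\dim F+1$. Every interval $[G,F]$ in the
face lattice is the face lattice of a polytope $F/G$ of rank $\rk F-\rk G$,
called a \emph{quotient} of $P$.

Put $n=\rk P$. A \emph{composition} of $n$ is a sequence $a=(a_1,\dots,a_p)$
of nonnegative integers with sum $n$. Let $N_P(a)$ be the number of chains of
faces
\[\emptyset=G_0\subseteq G_1\subseteq\dots\subseteq G_p=P,\qquad
\rk G_i-\rk G_{i-1}=a_i.\]
Thus $\Phi(P)=N_P(1,\dots,1)$ is the number of flags of $P$.

Our first theorem says that very short chains are already almost as numerous
as flags. Logarithms are natural, and $C,c$ denote positive absolute constants
which may change from line to line.

\begin{thm}\label{chains}
Let $P$ have rank $n\ge3$, and put $L=\log\log\Phi(P)$. There is a composition
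$a$ of $n$ with at most $CL$ parts such that
\[N_P(a)\ge\Phi(P)\,e^{-CLn\log n}.\]
\end{thm}

The proof finds a large family of flags which can be cut at $O(L)$ fixed ranks
so that every piece except the last is a flag of a simplex. The last piece
carries little information.

The second theorem concerns the low-dimensional faces that a polytope of high
dimension must have. For simple $d$-polytopes, Nikulin \cite{N} showed that
the average number of facets of a $k$-face is at most $2k+o(1)$ as
$d\to\infty$. For general polytopes, Kalai \cite{Ka} proved that dimension $5$
forces a triangle or a quadrilateral. Meisinger, Kleinschmidt and Kalai
\cite{MKK} proved that dimension $9$ forces a tetrahedral quotient and, for
rational polytopes, a $3$-face from a finite list. De Loera, Fang, Guo, Lu and
Zheng \cite{DL} recently showed that dimension $15$ forces a $3$-face with at
most $13$ facets.

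Conjectures of Kalai and Perles (see \cite{Ka,MKK}) predict that, for every
$k$, a large enough dimension forces a $k$-face from a finite list and a
quotient which is a $k$-simplex. We prove both statements with a nearly
quadratic bound on the dimension.

\begin{thm}\label{main}
Let $k\ge2$. Every convex polytope of dimension at least $Ck^2(\log k)^{23}$
has
\begin{enumerate}
\item[(a)] a $k$-dimensional face with at most $10^6k$ facets, and
\item[(b)] a quotient which is a $k$-dimensional simplex.
\end{enumerate}
\end{thm}

\begin{rmks}
(1) The contributions claimed here are Theorem \ref{chains} and the dimension
bound in Theorem \ref{main}. The cube shows that the number of facets in (a)
has the right order, and that ``quotient'' cannot be replaced by ``face'' in
(b). The numbers $10^6$ and $23$ have not been optimized. We do not know
whether a dimension linear in $k$ suffices.

(2) Kalai's cube--simplex conjecture \cite{Ka} asks for more: a $k$-face which
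is a simplex or a combinatorial cube. It is proved for simple polytopes in
\cite{DL}. We do not prove it. Theorem \ref{main} reduces it to $d$-polytopes
with at most $10^6d$ facets.

(3) For rational polytopes, (a) says that a projective toric variety of the
stated dimension contains a $k$-dimensional orbit closure whose class group
has rank at most $10^6k$.

(4) Nikulin's argument counts faces by their extreme vertices for a linear
function, which is the combinatorial form of localization at the fixed points
of a one-parameter subgroup. Braden \cite{Br} showed that this localization
preserves purity on singular varieties; see \cite{Br2} for consequences for
polytopes. We do not use the localization functor itself. Intersection
cohomology enters only through the decomposition and hard Lefschetz theorems,
in Lemma \ref{lefschetz}.

(5) Lemma \ref{lefschetz} has several antecedents. Its proof in dimension
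three is a form of Dehn's rigidity theorem. For simple polytopes it is the
familiar deduction of a Gr\"unbaum-type inequality from hard Lefschetz; compare
\cite{A}. Hinman \cite{H} bounded the number of vertices of an arbitrary
polytope in terms of its other face numbers. Counting by the chain rule for
entropy, as in the proof of Theorem \ref{chains}, is a standard technique.
\end{rmks}

\subsection{Reduction to counting chains}
We need the following comparison between faces of adjacent ranks.

\begin{lemma}\label{lefschetz}
Let $P$ have rank $a+b$, where $0\le a\le b$ and $b\ge1$. Then
\[N_P(a,b)\le(a+1)\,N_P(a+1,b-1).\]
\end{lemma}

The proof is in \S\ref{prooflef}. Repeated use of the lemma turns a large
supply of chains into a small face.

\begin{lemma}\label{transport}
Let $P$ have rank $n$, and let $a$ be a composition of $n$ with $p$ parts.
Suppose that $k\ge1$, and that $k\le\lceil n/p\rceil$ or $\binom k2<n$. Then
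$P$ has a face $F$ of rank $k$ with
\[\Phi(F)\le n^{pn}\,\Phi(P)/N_P(a).\]
\end{lemma}

\begin{proof}
As long as possible, replace two adjacent parts $(s,t)$ having $s\le t$ and
$t\ge1$ by $(s+1,t-1)$. Applying Lemma \ref{lefschetz} to the interval between
the neighboring members of each chain shows that a move divides $N_P$ by at
most $n$. A move increases one partial sum by $1$, so the process stops after
at most $pn$ moves.

The parts of the final composition $a'$ decrease strictly until they reach
zero. Hence $a'_1\ge n/p$ and $\binom{a'_1+1}2\ge n$, so $a'_1\ge k$ under
either hypothesis. Extend each chain counted by $N_P(a')$ to a chain with one
face of each rank $k,\dots,n$. Distinct chains have distinct extensions. An
extension starting at $F$ lies in $\Phi(F)$ flags. Therefore
$\Phi(P)\ge N_P(a')\min_F\Phi(F)$, where $F$ runs over the faces of rank $k$.
\end{proof}

In particular, let $n\ge3$ and $r=\binom n2+1$. Applying the lemma to a face of
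rank $r$ and the composition $(1,\dots,1)$, we see that every polytope of rank
at least $r$ has a face $F$ of rank $n$ with $\Phi(F)\le r^{r^2}$. For this
face,
\begin{equation}\label{apriori}
\log\log\Phi(F)\le C\log n.
\end{equation}

\subsection{Comparing numbers of facets}
The next lemma will improve a rough bound on the number of facets to a linear
one. Recall that a face of a polytope has no more facets than the polytope.

\begin{lemma}\label{ubt}
Let $h\ge1$. A polytope $F$ of dimension $4h$ with at most $4h\eta$ facets has
an $h$-dimensional face with at most $64\eta^{2/3}h$ facets.
\end{lemma}

\begin{proof}
Put $d=4h$. Let $m$ be the number of facets of $F$, and let $y$ be the least
number of facets of an $h$-face. Since $\eta\ge1$, we are done if $y^2<32md$.
So assume $y^2\ge32md$.

Let $G$ be a face of dimension at least $h$. The \emph{multiplicity} of a
facet $G'$ of $G$ is the number of facets $f$ of $F$ with $f\cap G=G'$; it is
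at least $1$. Let $\delta(G)$ be the sum of these multiplicities minus the
number of facets of $G$. Then $\delta(F)=0$.

Suppose $\dim G>h$. For a facet $G'$ of $G$, let $r(G')$ be the number of
facets $f$ of $F$ for which $f\cap G$ is a facet of $G'$. Each ridge $R$ of $G$
lies in exactly two facets of $G$, so $\sum_{G'}r(G')\le2m$. If $f\cap G'=R$,
then $f\cap G$ is either $R$ or the other facet of $G$ containing $R$. Distinct
facets $R$ of $G'$ give distinct other facets. It follows that
\[\delta(G')\le\delta(G)+r(G').\]

Descend from $F$ to an $h$-face, choosing at each step a facet $G'$ of
multiplicity one with $r(G')\le8m/y$. Along the way
$\delta\le8md/y\le y/4$. Each of the two conditions therefore excludes at most
$y/4$ facets, and there are always at least $y/2$ choices.

The final face lies in exactly $3h$ facets of $F$, so it is reached in at most
$(3h)!\le(4h)^{3h}$ ways. Thus $F$ has at least $(y/8h)^{3h}$ faces of
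dimension $h$.

By the upper bound theorem \cite{Mc}, the number of $h$-faces is at most
$\sum_{i=0}^d\binom ih b_i$, where $b_i=b_{d-i}=\binom{m-d+i-1}{i}$ for
$i\le d/2$. This is at most
\[2^{4h}\binom m{2h}\le(8e\eta)^{2h}.\]
Hence $y\le8h(8e\eta)^{2/3}\le64\eta^{2/3}h$.
\end{proof}

\begin{lemma}\label{quotient}
A polytope $F$ of rank $n\ge2$ with $m$ facets has a quotient which is a simplex
of rank at least $n^2/4m$.
\end{lemma}

\begin{proof}
Let $s(G)$ be the number of facets not containing the face $G$, and choose $G$
to maximize $s(G)-(2m/n)\rk G$. Comparison with the empty face gives
$\rk G\le n/2$. Comparison with the faces covering $G$ shows that each vertex
of $Q=F/G$ misses at most $r=\lfloor2m/n\rfloor$ facets of $Q$.

Let $T$ be a maximal simplex among the faces of $Q$, and suppose $T\ne Q$. Let
$T'$ cover $T$, and let $w$ be a vertex of $T'$ outside $T$. Every facet
containing $T$ but not $T'$ misses $w$. If there were $r$ such facets, they
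would be all the facets missing $w$. Then $w$ would be unique and $T'$ would be
a simplex, contrary to the choice of $T$. So each vertex of $Q/T$ misses at
most $r-1$ facets.

Every vertex misses at least one facet (the facet of a point being the empty
face). By induction there is a chain from $\emptyset$ to $Q$ with at most $r$
steps whose successive quotients are simplices. One of them has rank at least
$n/2r$.
\end{proof}

\subsection{Proof of Theorem \ref{chains}}
Write $\Phi=\Phi(P)$ and $\lambda=10^7\log n$. A probability measure $\mu$ on
flags gives random faces $F_0\subset\dots\subset F_n$ with $\rk F_i=i$. With $H$
denoting Shannon entropy, put
\[z_i(\mu)=\lambda+H(F_i\mid F_0,\dots,F_{i-1}),\qquad 1\le i\le n.\]
The function $\psi(z)=z-\lambda\log z$ is convex, and $0\le\psi'\le1$ on
$[\lambda,\infty)$. Define
\begin{equation}\label{Psi}
\Psi(\mu)=\sum_i\psi(z_i(\mu))=H(\mu)+n\lambda-\lambda\sum_i\log z_i(\mu).
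\end{equation}
Among the measures maximizing $\Psi$, choose one, $\nu$, which maximizes
$\sum_i(n-i)z_i$. This is possible by compactness.

\subsubsection*{Flips}
For $0<i<n$, the \emph{flip at $i$} replaces $F_i$ by the other face $F'_i$
between $F_{i-1}$ and $F_{i+1}$. It is an involution on flags, and also on
their initial segments ending in any rank greater than $i$. Its action on
measures therefore preserves $z_i+z_{i+1}$ and every other $z_j$. Since
$F_{i+1}=F_i\vee F'_i$, we have
\[H(F_{i+1}\mid F_0,\dots,F_i)\le H(F'_i\mid F_0,\dots,F_{i-1}).\]
So the effect of the flip is
\begin{equation}\label{flip}
(z_i,z_{i+1})\longmapsto(z_{i+1}+\delta,\;z_i-\delta)
\quad\text{for some }\delta\ge0.
\end{equation}

If $z_i(\nu)<z_{i+1}(\nu)$, this flip would not decrease $\Psi$, by convexity,
and it would increase $\sum(n-i)z_i$. Hence
\[z_1(\nu)\ge z_2(\nu)\ge\dots\ge z_n(\nu).\]

\subsubsection*{Conditioning}
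Let $B$ be an event with $\beta=\nu(B)\ge1/(2n^2)$, and let
$\mu=\nu(\,\cdot\mid B)$. We claim that
\begin{equation}\label{stable}
\Psi(\mu)\ge\Psi(\nu)-4\log n,\qquad
0.998\le z_i(\mu)/z_i(\nu)\le1.002\quad\text{for all }i.
\end{equation}

We may assume $\beta<1$. Let $\mu'$ be $\nu$ conditioned on the complement of
$B$, and put $\bar z_i=\beta z_i(\mu)+(1-\beta)z_i(\mu')$. The differences
$z_i(\nu)-\bar z_i$ are nonnegative. By the chain rule their sum is the entropy
of the indicator of $B$. This is at most $\log2$, and also at most
$\beta\log(e/\beta)\le4\beta\log n$.

Put $D(u)=u-1-\log u\ge0$. Then
\[\psi(z)=\psi(\bar z)+\psi'(\bar z)(z-\bar z)+\lambda D(z/\bar z).\]
Using the maximality of $\Psi(\nu)$, we get
\begin{align*}
\Psi(\nu)&\ge\beta\Psi(\mu)+(1-\beta)\Psi(\nu)
\ge\beta\Psi(\mu)+(1-\beta)\Psi(\mu')\\
&\ge\sum_i\psi(\bar z_i)+\beta\lambda\sum_iD(z_i(\mu)/\bar z_i)\\
&\ge\Psi(\nu)-4\beta\log n+\beta\lambda\sum_iD(z_i(\mu)/\bar z_i).
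\end{align*}
This gives the first inequality of (\ref{stable}). It also gives
$D(z_i(\mu)/\bar z_i)\le4\cdot10^{-7}$, whence
$|z_i(\mu)/\bar z_i-1|\le10^{-3}$. Since
$1-10^{-7}\le\bar z_i/z_i(\nu)\le1$, the claim follows.

\subsubsection*{Blocks}
Call the set of indices with $z_i(\nu)<4\lambda$ the \emph{tail}; it may be
empty. Divide the other indices greedily into consecutive \emph{blocks}, on each
of which $z_i(\nu)$ varies by a factor of at most $1.005$. Since
$z_1(\nu)\le\lambda+\log\Phi$, there are at most $CL$ blocks. Let $a$ be the
composition formed by the lengths of the blocks and the tail.

Let $A$ be the event that $F_t/F_s$ is a simplex for every block
$\{s+1,\dots,t\}$. We will show that $\nu(A)\ge1/2$.

If $A$ fails, then there are indices $h+1,\dots,b$ in one block such that
\begin{equation}\label{bad}
F_b/F_{h+1}\text{ and }F_{b-1}/F_h\text{ are simplices, but }F_b/F_h
\text{ is not.}
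\end{equation}
Necessarily $b-h\ge3$. There are at most $n^2$ pairs $(h,b)$, so it is enough
to show that (\ref{bad}) has probability less than $1/(2n^2)$ for each of them.

Suppose not, and let $\mu$ be $\nu$ conditioned on (\ref{bad}). Write
$z_i=z_i(\mu)$ and $Z=0.998\,z_b(\nu)$. By (\ref{stable}),
\[Z\ge3\lambda,\qquad Z\le z_i\le1.01Z\quad(h<i\le b).\]
If $\tilde\mu$ is obtained from $\mu$ by flips, then $H(\tilde\mu)=H(\mu)$ and
$\Psi(\tilde\mu)\le\Psi(\nu)$. So (\ref{Psi}) and (\ref{stable}) give
\begin{equation}\label{product}
\sum_i\log\frac{z_i(\tilde\mu)}{z_i}\ge-\frac{4\log n}{\lambda}>-\frac1{100}.
\end{equation}

In the polytope $Q=F_b/F_h$, the vertex $v=F_{h+1}$ is simple. Number its
neighbors $c_{h+2},\dots,c_b$ so that $F_i=F_{i-1}\vee c_i$. We regard $v$ and
the $c_i$ as faces of $P$. Until we reach a contradiction, all entropies are
taken under $\mu$ and conditioned on $F_0,\dots,F_h$.

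First flip at $b-1,b-2,\dots,h+1$, in this order. Since $F_b/F_{h+1}$ is a
simplex, the new face of rank $h+1$ is $c_b$. By (\ref{flip}), the entry $z_b$
moves to position $h+1$ and increases by some amount $uZ\ge0$. The entries it
passes decrease by nonnegative amounts with sum $uZ$. Thus (\ref{product})
implies
\[\log(1+u)-u/1.01>-1/100.\]
The left side is decreasing for $u\ge0.01$ and is less than $-0.02$ at $u=1/4$.
So $u<1/4$, that is,
\begin{equation}\label{down}
H(c_b)<z_b+Z/4-\lambda.
\end{equation}

Next, starting again from $\mu$, flip at $h+1,\dots,b-2$. The new flag lists
the vertices of the simplex $F_{b-1}/F_h$ in the order
$c_{h+2},\dots,c_{b-1},v$. The entry $z_{h+1}$ moves to position $b-1$ and
decreases by some $u'Z\ge0$. The entries it passes increase by nonnegative
amounts with sum $u'Z$. Now (\ref{product}) implies
\[u'+\log(1-u'/1.01)>-1/100.\]
The left side is decreasing for $u'\ge0.01$ and is less than $-0.03$ at
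$u'=1/4$. Hence
\[H(v\mid c_{h+2},\dots,c_{b-1})>3Z/4-\lambda.\]
Since $H(F_b\mid v,c_{h+2},\dots,c_{b-1})=z_b-\lambda$, we obtain
\begin{equation}\label{up}
H(v,F_b\mid c_{h+2},\dots,c_{b-1})>z_b+3Z/4-2\lambda.
\end{equation}

On the other hand, $c_{h+2},\dots,c_b$ leave at most two possibilities for
$(v,F_b)$. To see this, note that these points span a hyperplane $\Pi$ in the
affine hull of $Q$. Since $Q$ lies in its tangent cone at $v$, the part of $Q$
on the side of $\Pi$ containing $v$ is the simplex with vertices
$v,c_{h+2},\dots,c_b$. As $Q$ is not a simplex, $\Pi$ does not support $Q$.
Therefore no proper face of $Q$ contains all the $c_i$, and $F_b$ is their
join. Moreover $v$ is the only vertex strictly on its side of $\Pi$, and there
are two sides.

It follows that the left side of (\ref{up}) is at most $H(c_b)+\log2$. Together
with (\ref{down}), this gives $Z/2<\lambda+\log2$, which contradicts
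$Z\ge3\lambda$. We have proved that $\nu(A)\ge1/2$.

\subsubsection*{Counting}
Now let $\mu=\nu(\,\cdot\mid A)$, and let $\nu_0$ be the uniform measure on
flags. By (\ref{stable}), $\Psi(\mu)\ge\Psi(\nu_0)-4\log n$. Since
$z_i(\mu)\ge\lambda$ and $z_i(\nu_0)\le\lambda+\log\Phi$, formula (\ref{Psi})
gives
\[H(\mu)\ge\log\Phi-4\log n-n\lambda\log\Bigl(1+\frac{\log\Phi}{\lambda}\Bigr).\]

On $A$, the part of the flag preceding the tail takes at most $n!\,N_P(a)$
values, because a simplex of rank $r$ has $r!$ flags. By (\ref{stable}), each
index in the tail contributes at most $4\lambda$ to the entropy. So
\[H(\mu)\le\log N_P(a)+\log n!+4n\lambda.\]
Comparing the two bounds proves Theorem \ref{chains}.

\subsection{Proof of Theorem \ref{main}}
Let $n$ be large, and let $P$ have rank greater than $\binom n2$. By
(\ref{apriori}), $P$ has a face of rank $n$ with $L\le C\log n$. Apply Theorem
\ref{chains} to this face, and then Lemma \ref{transport}. We obtain a face $F$
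of some rank $r$ with
\[r\ge cn/\log n,\qquad\log\Phi(F)\le Cn(\log n)^2.\]

If every face of $F$ of dimension at least $r/3$ has at least $y$ facets, then
choosing flags from the top down gives $\Phi(F)\ge y^{r/2}$. So one such face
has at most $\exp(C(\log n)^3)$ facets, and the same is true of all its faces.
Thus there are absolute constants $c_1>0$ and $C_1\ge1$ such that $P$ has, in
every dimension up to $c_1n/\log n$, a face with at most $\exp(C_1(\log n)^3)$
facets.

Let $j$ be the least integer with $(3/2)^j\ge2C_1(\log n)^3$. Since
$3\log4/\log(3/2)<10.3$, we have $4^j\le C(\log n)^{10.3}$. Take
\[n=\lceil C_2k(\log k)^{11.3}\rceil.\]
If the absolute constant $C_2$ is large enough, then $4^jk\le c_1n/\log n$ for
all $k\ge2$. Also $\binom n2\le Ck^2(\log k)^{23}$, so this value of $n$ is
allowed by the hypothesis of the theorem.

Start from a face of dimension $4^jk$ with at most $\exp(C_1(\log n)^3)$
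facets, and apply Lemma \ref{ubt} $j$ times. If $\eta$ is an upper bound for
the ratio of facets to dimension, each application replaces $\eta/2^{18}$ by
$(\eta/2^{18})^{2/3}$. We arrive at a $k$-dimensional face with at most
$2^{18}e^{1/2}k<10^6k$ facets. This proves (a).

For (b), apply (a) with $4\cdot10^6(k+1)$ in place of $k$, which only changes
$C$. By Lemma \ref{quotient} the resulting face has a quotient which is a
simplex of rank at least $k+1$. Theorem \ref{main} follows.

\subsection{Proof of Lemma \ref{lefschetz}}\label{prooflef}
The case $a=0$ is clear. Otherwise put $d=\dim P$, $j=a-1$ and $q=d-j$, so that
$d-2j\ge1$. Let $\Sigma$ be the normal fan of $P$ in the Euclidean space
$\R^d$, and let $\ell$ be the support function of $P$. The $j$-faces and the
$(j+1)$-faces of $P$ correspond to the cones of dimension $q$ and $q-1$,
respectively.

We first recall what we need about the intersection cohomology of fans. Grade
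polynomials so that linear functions have degree one. Let $\fm$ be the ideal
they generate, and write $\ol M=M/\fm M$ for a graded module $M$. Let $\cA$
denote the sheaf of conewise polynomial functions on a fan, and let $\cL$ be
the minimal extension sheaf of $\Sigma$. For a sheaf $\mathcal F$ and a cone
$\tau$, write $\mathcal F(\tau,\partial\tau)$ for the sections on $\tau$
vanishing on its boundary. Fix a simplicial subdivision
$\pi\colon\Sigma'\to\Sigma$.

\begin{enumerate}
\item[(i)] The sheaf $\cL$ is flabby, and is a direct summand of $\pi_*\cA$ as a
sheaf of graded $\cA$-modules (the decomposition theorem \cite{BBFK,BL}).
\item[(ii)] If $\tau\in\Sigma$ has dimension $q$, then
$\ol{\cL(\tau,\partial\tau)}$ and $\ol{\pi_*\cA(\tau,\partial\tau)}$ are both
one-dimensional in degree $q$ (Poincar\'e duality for quasi-convex fans
\cite{BBFK}).
\item[(iii)] The map $\ell^{d-2j}\colon\ol{\cL(\Sigma)}_j\to\ol{\cL(\Sigma)}_q$
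is an isomorphism (the hard Lefschetz theorem \cite{Kr}).
\end{enumerate}

We also use the standard description of $\ol{\cA(\Delta)}$ for a simplicial fan
$\Delta$, dual to the identification of linear stresses with Minkowski weights
\cite{L,Mc2}. Choose a generator $v$ of each ray. Let $x_v$ be the conewise
linear function equal to $1$ at $v$ and to $0$ on the other rays, and put
$x_\sigma=\prod_{v\in\sigma}x_v$.

\begin{enumerate}
\item[(iv)] The space $\ol{\cA(\Delta)}_i$ is spanned by the $x_\sigma$ with
$\dim\sigma=i$. The relations are spanned by $\sum_v m(v)x_{\rho+v}$, where
$\rho$ is a cone of dimension $i-1$, $m$ is a linear function vanishing on
$\rho$, and $\rho+v$ runs over the cones covering $\rho$.
\end{enumerate}

For a facet $\rho$ of a cone $\tau$, let $u_{\tau/\rho}$ be the unit normal to
$\rho$ in the span of $\tau$, pointing into $\tau$. Let $\ell_\tau$ be the
linear function on that span which agrees with $\ell$ on $\tau$. Consider real
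functions $w$ on the $q$-cones of $\Sigma$ satisfying
\begin{equation}\label{balance}
\sum_{\tau\supset\rho}w(\tau)\,u_{\tau/\rho}=0,\qquad
\sum_{\tau\supset\rho}w(\tau)\,\ell_\tau(u_{\tau/\rho})=0
\end{equation}
for every $(q-1)$-cone $\rho$. The first sum lies in $\rho^\perp$, which has
dimension $j+1$. So there are $j+2=a+1$ linear equations for each $\rho$, and
the lemma will follow if the only solution is $w=0$.

Let $w$ be a solution. Let $\Delta$ be the subfan of $\Sigma'$ which subdivides
the $q$-skeleton of $\Sigma$, and give each $q$-cone of $\Delta$ the weight of
the $q$-cone of $\Sigma$ containing it. Then (\ref{balance}) holds on $\Delta$.
Indeed, at a $(q-1)$-cone meeting the interior of a $q$-cone of $\Sigma$ there
are two terms, and they cancel. At every other $(q-1)$-cone the equations are
those of $\Sigma$.

Let $\vol\sigma$ be the volume of the parallelepiped spanned by the generators
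of $\sigma$, and set $\phi(x_\sigma)=w(\sigma)/\vol\sigma$. If $\sigma=\rho+v$
and $g$ is a linear function on the span of $\sigma$ vanishing on $\rho$, then
\[g(v)/\vol\sigma=g(u_{\sigma/\rho})/\vol\rho.\]
By (iv) and the first equation of (\ref{balance}), $\phi$ therefore defines a
linear functional on $\ol{\cA(\Delta)}_q$.

If $\dim\rho=q-1$ and $m$ is a linear function agreeing with $\ell$ on $\rho$,
the same formula gives
\[\phi(\ell x_\rho)=\phi((\ell-m)x_\rho)=
\frac1{\vol\rho}\sum_{\sigma\supset\rho}w(\sigma)
(\ell_\sigma-m)(u_{\sigma/\rho})=0.\]
So $\phi$ vanishes on multiples of $\ell$. Since $d-2j\ge1$, (i) and (iii) show
that $\phi$ vanishes on the restriction to $\Delta$ of every element of
$\cL(\Sigma)_q$.

Suppose that $w(\tau)\ne0$ for some $\tau\in\Sigma$, and put
$K=\pi_*\cA(\tau,\partial\tau)$. Extension by zero embeds $K$ in $\cA(\Delta)$.
The functional induced by $\phi$ on $\ol K_q$ is nonzero, since $K$ contains
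$x_\sigma$ for every $q$-cone $\sigma\subseteq\tau$ of $\Delta$. By (i) and
(ii), the map $\ol{\cL(\tau,\partial\tau)}_q\to\ol K_q$ is an isomorphism. Hence
there is a section $s\in\cL(\tau,\partial\tau)_q$ with $\phi(s)\ne0$.

Extend $s$ by zero to the $q$-skeleton of $\Sigma$, and then by flabbiness to
an element of $\cL(\Sigma)_q$. We have just seen that $\phi$ vanishes on all
such elements. This contradiction shows that $w=0$.

\begin{thebibliography}{BBFK}

\bibitem[A]{A} K.~Adiprasito, \emph{Combinatorial Lefschetz theorems beyond
positivity}, arXiv:1812.10454.

\bibitem[BBFK]{BBFK} G.~Barthel, J.-P.~Brasselet, K.-H.~Fieseler and L.~Kaup,
\emph{Combinatorial intersection cohomology for fans}, Tohoku Math. J.
\textbf{54} (2002), 1--41.

\bibitem[Br1]{Br} T.~Braden, \emph{Hyperbolic localization of intersection
cohomology}, Transform. Groups \textbf{8} (2003), 209--216.

\bibitem[Br2]{Br2} T.~Braden, \emph{Remarks on the combinatorial intersection
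cohomology of fans}, Pure Appl. Math. Q. \textbf{2} (2006), 1149--1186.

\bibitem[BL]{BL} P.~Bressler and V.~Lunts, \emph{Intersection cohomology on
nonrational polytopes}, Compositio Math. \textbf{135} (2003), 245--278.

\bibitem[DL]{DL} J.~A.~De Loera, E.~X.~Fang, S.~Guo, J.~Lu and H.~Zheng,
\emph{On unavoidable faces of high-dimensional polytopes}, arXiv:2609.00397.

\bibitem[H]{H} J.~Hinman, \emph{A positive answer to B\'ar\'any's question on
face numbers of polytopes}, arXiv:2204.02568.

\bibitem[Ka]{Ka} G.~Kalai, \emph{On low-dimensional faces that high-dimensional
polytopes must have}, Combinatorica \textbf{10} (1990), 271--280.

\bibitem[Kr]{Kr} K.~Karu, \emph{Hard Lefschetz theorem for nonrational
polytopes}, Invent. Math. \textbf{157} (2004), 419--447.

\bibitem[L]{L} C.~W.~Lee, \emph{P.L.-spheres, convex polytopes, and stress},
Discrete Comput. Geom. \textbf{15} (1996), 389--421.

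\bibitem[Mc1]{Mc} P.~McMullen, \emph{The maximum numbers of faces of a convex
polytope}, Mathematika \textbf{17} (1970), 179--184.

\bibitem[Mc2]{Mc2} P.~McMullen, \emph{Weights on polytopes}, Discrete Comput.
Geom. \textbf{15} (1996), 363--388.

\bibitem[MKK]{MKK} G.~Meisinger, P.~Kleinschmidt and G.~Kalai, \emph{Three
theorems, with computer-aided proofs, on three-dimensional faces and quotients
of polytopes}, Discrete Comput. Geom. \textbf{24} (2000), 413--420.

\bibitem[N]{N} V.~V.~Nikulin, \emph{On the classification of arithmetic groups
generated by reflections in Lobachevsky spaces}, Izv. Akad. Nauk SSSR Ser. Mat.
\textbf{45} (1981), 113--142.

\end{thebibliography}
\end{document}
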